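\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator\M{Mod}
\DeclareMathOperator\T{Teich}
\DeclareMathOperator\Tw{Tw}

\begin{document}

\title{Critical exponents and direct products in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a surface of fixed genus with $n$ punctures, and let $h$ be the dimension of its Teichm\"uller space. We show that for large $n$, every subgroup of $\M(S)$ with critical exponent at least $(\frac12+\epsilon)h$ contains a direct product of $cn$ non-abelian free groups, supported on disjoint subsurfaces of bounded complexity. In particular free, hyperbolic and purely pseudo-Anosov subgroups have critical exponent at most $(\frac12+o(1))h$. The constant $\frac12$ is sharp.
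\end{abstract}

\section{Introduction}
When a group $G$ acts properly by isometries on a metric space, the first invariant of its orbit growth is the critical exponent
$$\delta_G=\limsup_{R\to\infty}\frac1R\log\sharp\{\phi\in G: d(o,\phi o)\leq R\}.$$
A classical problem asks what a large exponent forces on the group. Phillips--Sarnak \cite{PS} and Doyle \cite{Doyle} showed that exponents of classical Schottky groups stay away from the maximum in dimensions at least three. Bowen \cite{Bowen} obtained a gap for free Kleinian groups in even dimensions at least four, and Corlette \cite{Corlette} found one for groups of infinite covolume in quaternionic hyperbolic space.

Now let $S=S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures, and let $\M(S)$ act on the Teichm\"uller space $\T(S)$ with the Teichm\"uller metric. The whole group has exponent $h=6g-6+2n$ \cite{ABEM}. Gekhtman and Ma \cite{GM} proved that the orbits of a non-elementary subgroup with finite Bowen--Margulis measure grow like a constant times $e^{\delta_GR}$. Their formula leaves open how large $\delta_G$ can be, and what it says about $G$. We answer these questions asymptotically for surfaces with many punctures. We assume neither finite generation nor any dynamical condition.

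For a subgroup $G$ of $\M(S)$, let $r_k(G)$ be the largest number of disjoint essential subsurfaces such that each is a sphere with at most $k$ punctures and boundary components in total, and each supports a non-abelian free subgroup of $G$. These free groups generate their direct product.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
For every $g\geq0$ and $\epsilon>0$ there are $k$ and $n_0$ such that, for all $n\geq n_0$, every subgroup $G$ of $\M(S_{g,n})$ satisfies
$$\delta_G\leq\Big(\frac12+\epsilon\Big)h+k\,r_k(G).$$
\end{theorem}

Thus if $\delta_G\geq(\frac12+2\epsilon)h$, then $G$ contains a direct product of at least $\epsilon h/k$ non-abelian free groups, each supported on a subsurface whose size does not depend on $n$. The case $g=0$ covers the braid groups modulo their centers. For groups without large products we obtain the exact asymptotic bound.

\begin{corollary}\label{cor:intro}
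Fix $g$ and let $n\to\infty$. The supremum of $\delta_G$ over the free subgroups of $\M(S_{g,n})$ is $(\frac12+o(1))h$. So is the supremum over all subgroups which do not contain $F_2\times F_2$.
\end{corollary}

Several earlier results bound exponents from below by half of the ambient one. Arzhantseva and Cashen \cite{AC} proved that infinite normal subgroups of $\M(S)$ have exponent greater than $h/2$. In hyperbolic groups, Coulon, Louvaris, Wise and Yehuda \cite{CLWY} showed that free subgroups leave no gap in the lower half of the range. Theorem \ref{thm:intro} goes in the opposite direction, and it cannot follow from the presence of contracting elements alone. Indeed $\M(S_{0,4})$ is virtually free, and $\M(S)$ contains free sub\emph{semi}groups with exponent arbitrarily close to $h$ \cite{Yang}.

The proof has three parts. As in Eskin--Mirzakhani \cite{EM}, we divide geodesics into steps of a fixed length $T$, but here $T$ is independent of $n$. First, the separator theorem of Lipton--Tarjan \cite{LT,GHT} splits a step into independent moves on subsurfaces of bounded complexity. This was suggested by the use of planar partitions for error-correcting codes by Bravyi, Poulin and Terhal \cite{BPT}. Second, by the Tits alternative, a subsurface which supports no non-abelian free subgroup of $G$ behaves as if $G$ were trivial. Third, on such a subsurface the operator describing a step has norm about the square root of the volume of a ball. That estimate is related to the rapid decay theorem of Behrstock--Minsky \cite{BM}, to Ma's Harish-Chandra estimates \cite{Ma}, and to the count of finite order elements by Dowdall--Masur \cite{DM}. The constants in those works depend on the surface. We need errors which are only exponential in its complexity, and we obtain them from a rank computation in the homology of a double cover.

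The separator theorem is where we need the genus to be small compared with $n$. For closed surfaces of large genus we obtain the conclusion only for subgroups of the hyperelliptic mapping class group, and we do not know whether it holds in general.

\section{Backgrounds on surfaces and kernels}
We refer to \cite{FM} for mapping class groups. The genus $g$ is fixed and $n\geq5$. Curves are simple, closed, essential and non-peripheral, and the components of a multicurve are pairwise non-isotopic. The group generated by the Dehn twists $D_c$ about the components of a multicurve $\gamma$ is denoted by $\Tw(\gamma)$.

\medskip
\noindent{\bf Convention:} The letter $C$ denotes constants which depend at most on $g$. Its value may change from line to line.

\medskip
\noindent\textbf{Short curves.}~~For $X\in\T(S)$ and a curve $c$ of hyperbolic length $\ell_X(c)$, put
$$M_c(X)=\max\{1,1/\ell_X(c)\},\qquad w(X)=\prod_cM_c(X).$$
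Wolpert's inequality and the collar lemma give the following.
\begin{enumerate}
\item[(A.1)] $M_c(Y)\leq e^{2d(X,Y)}M_c(X)$.
\item[(A.2)] The curves with $M_c(X)>1$ have disjoint collars of moduli at least $M_c(X)/C$. Hence a multitwist $\prod D_c^{a_c}$ about these curves with $|a_c|\leq M_c(X)$ moves $X$ by at most $C$.
\end{enumerate}

\noindent\textbf{Arc systems.}~~An \emph{arc system} on a punctured surface $Z$ is an isotopy class of disjoint, pairwise non-isotopic, essential arcs joining punctures. It is \emph{filling} if it cuts $Z$ into polygons. Let $\mathcal A(Z)$ be the set of filling arc systems. The stabilizer of such a system acts freely on its oriented arcs, so it has order at most $6|\chi(Z)|$.

We regard the components $Z_j$ of the complement of a multicurve $\gamma$ as punctured surfaces. Put $\alpha\in\mathcal A(Z)$ in minimal position with $\gamma$, intersect it with $Z_j$ and remove parallel copies. This defines $\alpha|_{Z_j}\in\mathcal A(Z_j)$, and $\sum_ji(\alpha|_{Z_j},\beta|_{Z_j})\leq i(\alpha,\beta)$.

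\begin{lemma}\label{lem:count}
Suppose that $|\chi(Z)|\leq m$.
\begin{itemize}
\item[(1)] At most $(2+I/m)^{Cm}$ arc systems or multicurves meet a given $\alpha\in\mathcal A(Z)$ at most $I$ times.
\item[(2)] The systems $\beta\in\mathcal A(Z)$ with $i(\beta,\gamma)\leq I$ and with prescribed restrictions $\beta|_{Z_j}$ lie in at most $C^{m+I}$ orbits of $\Tw(\gamma)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (1), cut along $\alpha$. We obtain disjoint chords in polygons with at most $6m$ sides in total. Their parallel classes form a non-crossing diagram with at most $Cm$ chords, for which there are at most $C^m$ choices. The multiplicities add up to at most $I+3m$. For (2), there are at most $2^{I+3m}$ choices of multiplicities for the restricted arcs. Up to twisting, there are $\prod_{c\in\gamma}i(\beta,c)\leq2^I$ ways to glue them.
\end{proof}

\noindent\textbf{Twisting.}~~The annular cover of a curve $c$ is compactified to a closed annulus. An arc system or curve crossing $c$ has lifts joining the two boundary circles. A point $X\in\T(S)$ also determines such arcs, namely the vertical segments of the flat cylinder conformal to the cover. We write $d_c$ for the resulting distance in the annular complex \cite[Section 2]{MM}. Up to a bounded error, it is the number of crossings of two such arcs.
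\begin{enumerate}
\item[(A.3)] A multitwist about curves which do not cross $c$ translates the annular complex by the exponent of $D_c$, up to an error $C$. If $c$ is a curve in $Z_j$, then $d_c(\alpha|_{Z_j},\beta|_{Z_j})$ differs from $d_c(\alpha,\beta)$ by at most $C$.
\item[(A.4)] If the arc systems or curves $\alpha,\beta$ cross every component of a multicurve $\gamma$, then $\sum_{c\in\gamma}d_c(\alpha,\beta)\leq i(\alpha,\beta)+C|\gamma|$.
\item[(A.5)] $d_c(X,Y)\leq Ce^{d(X,Y)}\sqrt{M_c(X)M_c(Y)}$.
\end{enumerate}
The first two are standard: lifted geodesics cross a bounded number of times outside the collar of a short curve, and collars are embedded and disjoint. For (A.5), let $\theta,\theta'\in\mathbb R/\mathbb Z$ be the angular coordinates on the two covers, identified by the Teichm\"uller map. Their Dirichlet energies on the cover of $X$ are at most $\pi/\ell_X(c)$ and $e^{2d(X,Y)}\pi/\ell_Y(c)$. The average number of crossings of their level sets is $\int|d\theta\wedge d\theta'|$, and we apply Cauchy--Schwarz.

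\medskip
\noindent\textbf{Kernels.}~~We use operator norms in the form given by the Schur test. Let $G$ act on a countable set $\Omega$. A \emph{kernel} is a $G$-invariant function $K:\Omega\times\Omega\to[0,\infty)$. Define $\|K\|_G$ to be the infimum of the numbers $N$ for which there are kernels $K_1,K_2$ with
$$K(x,y)\leq\sqrt{K_1(x,y)K_2(x,y)},\qquad\sum_yK_1(x,y)\leq N,\qquad\sum_xK_2(x,y)\leq N.$$
For the trivial group we write $\|K\|$.

\begin{lemma}\label{lem:kernel}
The norm is monotone, subadditive, and submultiplicative under composition. Moreover, let $f:\Omega\to\Omega'$ be equivariant.
\begin{itemize}
\item[(1)] If $G$ acts freely, then $\sum_{\phi\in G}K(x,\phi x)\leq\|K\|_G$.
\item[(2)] If $G$ is amenable, then $\|K\|_G=\|K\|$.
\item[(3)] If $K(x,y)=0$ whenever $f(x)\neq f(y)$, then $\|K\|_G\leq\sup_b\|K|_{f^{-1}(b)}\|_{G_b}$.
\item[(4)] Suppose that $K(x,y)=J(x,y)K'(f(x),f(y))$, where the kernel $J$ has sum at most $B$ over each fiber of $f$, in either variable. Then $\|K\|_G\leq B\|K'\|_G$.
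\item[(5)] If the fibers of $f$ have at most $B$ points, then $\|f_*K\|_G\leq B\|K\|_G$, where $f_*K$ is obtained by summing over the fibers in both variables.
\end{itemize}
\end{lemma}
\begin{proof}
For sums, compositions and (5), perform the same operation on $K_1$ and $K_2$ and use Cauchy--Schwarz. Part (1) follows from Cauchy--Schwarz and $K_2(x,\phi x)=K_2(\phi^{-1}x,x)$. For (2), average $K_i(\phi x,\phi y)$ with an invariant mean. For (3), choose $K_1,K_2$ over one point $b$ in each orbit and translate them. For (4), take $K_i(x,y)=J(x,y)K_i'(f(x),f(y))$.
\end{proof}

\section{A spectral estimate on punctured spheres}
In this section $Z$ is a sphere with $m\geq4$ punctures, and $h_Z=2m-6$.

\begin{proposition}\label{prop:half}
Let $L\geq C\log^2m$, $s\geq1$ and $q\geq0$ be integers. Let $K$ be the indicator function of the pairs $\alpha,\beta\in\mathcal A(Z)$ such that $i(\alpha,\beta)\leq mL^s$, and such that every multicurve has at most $q$ components $c$ with $d_c(\alpha,\beta)>L$. Then
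$$\|K\|\leq C^{sm}L^{Cm}(mL^s)^{C(q+m/L)}\,L^{sh_Z/2}.$$
\end{proposition}

The last factor is the main term. Using a fixed foliation, we will describe $\beta$ given $\alpha$, and $\alpha$ given $\beta$. At every scale, the two descriptions together will need only about $h_Z$ new coordinates, rather than $2h_Z$.

\subsection{Coordinates for triangulations}
Fix a generic measured foliation $\mathcal F$ on $Z$. It has no saddle connections, a one-pronged singularity at each puncture, and $m-4$ three-pronged singularities. We call these $2m-4$ points \emph{branch points}. The half-leaves issuing from them are the \emph{prongs}. There are exactly $2h_Z$ prongs, and each is dense. On the double cover $\widehat Z$ of the closed sphere branched at these points, the foliation is oriented. The group $H_1(\widehat Z;\mathbb Z)$ has rank $h_Z$, and the deck involution acts on it by $-1$.

Draw each ideal triangulation $x$ transverse to $\mathcal F$ and away from the three-pronged singularities, by writing $\mathcal F$ in normal coordinates for $x$. Consider a polygon with transverse sides, and let $j$ be the number of its corners which contain no leaf direction. By the Poincar\'e--Hopf formula it has $j-2$ singularities in its interior. Thus each triangle of $x$ contains the beginning of at most three prongs. Also, a bigon or half-bigon between two triangulations is foliated by segments joining its two sides. So any two triangulations can be put in minimal position by an isotopy along leaves.

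The preimage of a triangulation $y$ is transverse to an oriented foliation, so it is an oriented cycle. Let $[y]\in H_1(\widehat Z;\mathbb Z)$ be its class. This is a version of the shear coordinates of Thurston and Bonahon \cite{Bonahon}. The next proof is the usual argument for homologous cross sections \cite{Fried}.

\begin{lemma}\label{lem:inj}
A triangulation $y$ is determined by $[y]$ and by its valences at the punctures.
\end{lemma}
\begin{proof}
Let $y,y'$ have the same data. On the universal cover of $\widehat Z$, let $f$ be an integer-valued function which is locally constant off the preimage of $y$, and which increases by one each time a leaf crosses it. Over a puncture, give $f$ the average of its values just before and just after along the leaf. Define $f'$ in the same way. Since $[y]=[y']$, the difference $f-f'$ descends to $\widehat Z$. The involution reverses the leaves, so $f-f'$ becomes odd after we add a constant to $f'$. It then vanishes at every branch point. The constant is an integer because the valences agree.

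On each leaf, slide the point where $f$ jumps from $r$ to $r+1$ to the corresponding point for $f'$. No branch point is passed, and if one of the two points lies over a puncture then they coincide. This homotopy commutes with the involution and carries $y$ to $y'$.
\end{proof}

Choose an initial segment, possibly trivial, of each prong. A branch point together with its segments is a \emph{star}. The stars are disjoint, and they cut $x$ into subarcs which we call \emph{ties}. A tie $\kappa$ extends along the stars to a path between branch points. The two lifts of this path, with opposite orientations, form an integral cycle $\widehat\kappa$.

Let $\Gamma$ be the union of all the stars and some ties, and let $V\subset H_1(\widehat Z;\mathbb Q)$ be spanned by the cycles of these ties. Since the involution acts by $-1$, the space $V$ is the image of the first homology of the preimage of $\Gamma$. By duality, $V^\perp$ is the image of the anti-invariant homology of the complement. Hence
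\begin{equation}\label{eq:rank}
\dim V\geq h_Z-\sum_Fb(F).
\end{equation}
Here $F$ runs over the complementary regions of $\Gamma$, and $b(F)$ equals $-\chi(F)$ if the preimage of $F$ is connected and $1-\chi(F)$ otherwise.

\begin{lemma}\label{lem:rank}
Let $I$ be the set of prongs with non-trivial segments. Suppose that these segments end off $x$, and that each of them has a tie of $\Gamma$ on both sides. Then there is a family of complementary annuli, whose cores form a multicurve, such that after adding one tie across each of them we have $\dim V\geq|I|/2$.
\end{lemma}
\begin{proof}
Each prong leaves its star into one region $F$. We call this exit a \emph{tip} of $F$. Along the boundary of $F$, a side of a tie contributes two right-angled corners and a tip contributes a half turn in the opposite direction. The Poincar\'e--Hopf formula therefore reads
$$2\chi(F)=\sharp\{\text{sides of ties facing }F\}-\sharp\{\text{tips of }F\}.$$
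Let $u(F)$ count the tips of $F$ whose prongs are not in $I$. Then $\sum_Fu(F)=2h_Z-|I|$.

An end of $F$ is either an isolated branch point, all of whose tips are counted by $u(F)$, or a cycle in which ties alternate with stretches along stars. A stretch containing the tip of a prong in $I$ contains no other tip, by hypothesis. No stretch contains three tips, because $x$ avoids the three-pronged singularities. Let $v(F)\leq u(F)/2$ be the number of stretches with two tips.

If some end of $F$ is an isolated branch point, then $b(F)=-\chi(F)\leq u(F)/2$. Otherwise $-2\chi(F)\leq v(F)$. If $\chi(F)<0$, this gives $v(F)\geq2$ and
$$b(F)\leq1+v(F)/2\leq u(F)/2.$$
A disc has $b(F)=0$ and an annulus has $b(F)\leq1$. Thus $b(F)\leq u(F)/2$ except possibly for annuli with $u(F)\leq1$ and with no isolated branch point as an end. We take these as our family.

For such an annulus $v(F)=0$. Each end has at least as many ties as tips, and $\chi(F)=0$ forces equality at both ends. So $\mathcal F$ has rotation number zero along the core. By Poincar\'e--Hopf, each side of the core contains two more punctures than three-pronged singularities. In particular the core is essential and non-peripheral. The region between two such cores contains a branch point, and has equally many punctures and three-pronged singularities. So it contains a puncture, and the cores are not isotopic. Since $x$ fills, some tie crosses each annulus. Adding it turns the annulus into a disc, and (\ref{eq:rank}) completes the proof.
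\end{proof}

\subsection{Proof of Proposition \ref{prop:half}}
Complete each filling arc system to an ideal triangulation by repeatedly joining alternate vertices of its polygons. A chord of a polygon then crosses at most $C\log m$ diagonals. So the completions $x,y$ of $\alpha,\beta$ satisfy $i(x,y)\leq C\log^2m\,(i(\alpha,\beta)+m)$, and $d_c$ changes by at most $C$. A triangulation contains at most $2^{3m}$ arc systems. By Lemma \ref{lem:kernel}(4), after replacing $s$ by $s+1$, it suffices to treat pairs of triangulations such that $i(x,y)\leq mL^s$ and each multicurve has at most $q$ components with $d_c(x,y)>2L$.

Put such a pair in generic minimal position by sliding along leaves. Its \emph{local data} are the cyclic orders, at all punctures, of the prong and the ends of $x$ and $y$. For given $x$ there are at most $C^m$ possibilities. The local data determine the valences of $y$ and the contribution of the punctures to each intersection number $\widehat\kappa\cdot[y]$. The remaining contribution is at most twice the \emph{weight} of $\kappa$, defined as the number of crossings of $y$ with the extended path.

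\medskip
\noindent\textbf{Levels $0,\dots,s$.}~~For $0\leq j\leq s$, let $I_j$ be the set of prongs along which the $L^{s-j}$-th point of $x$ comes before the $L^j$-th point of $y$. Stop each prong of $I_j$ just after that point of $x$, and give the other prongs trivial segments. On each side of each non-trivial segment, choose uniformly at random one of the $L^{s-j}$ ties which start there. Let $\Gamma_j$ be the resulting graph. It depends only on $x$, $I_j$ and the random choices.

Each tie is chosen with probability at most $2L^{j-s}$. So with probability at least $\frac12$ the chosen ties meet $y$ at most $4mL^j$ times in total. Assume that this happens. Each prong segment meets $y$ at most $L^j$ times, so $y\setminus\Gamma_j$ has at most $CmL^j$ components. Also, all but $Cm/L$ of the chosen ties have weight at most $CL^{j+1}$.

Now add the ties given by Lemma \ref{lem:rank}. All but $q+Cm/L$ of the annuli contain at most $L^{j+1}$ components of $y\setminus\Gamma_j$ and have a core with $d_c(x,y)\leq2L$. Lift such an annulus to the annular cover. Lifts of $x$ and $y$ form no bigons there, so any two of them cross at most $2L+C$ times. Hence the added tie has weight at most $CL^{j+2}$. We conclude that the ties of weight at most $CL^{j+2}$ span a space of dimension
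\begin{equation}\label{eq:rj}
\rho_j\geq|I_j|/2-q-Cm/L.
\end{equation}

\noindent\textbf{Level $s+1$.}~~Stop every prong at its first point of $x$, and take all ties. The complementary regions are discs, so the cycles span $H_1(\widehat Z;\mathbb Q)$ by (\ref{eq:rank}). Each triangle of $x$ contains at most three prong segments. By Poincar\'e--Hopf, a component of $y\setminus x$ meets each of them at most once. Each segment is used by two ties, so the total weight is at most $CmL^s$. In particular the ties of weight at most $L^{s+1}$ span a space of dimension at least $h_Z-Cm/L$.

\medskip
\noindent\textbf{Counting.}~~A \emph{message} consists of local data, sets $I_0,\dots,I_s$, and a subset of the ties at each level. There are at most $C^{sm}$ messages. Given $x$ and the random choices, the \emph{list} of a message consists of the triangulations $y'$ with the prescribed valences for which the following holds. The number $\widehat\kappa\cdot[y']$ is within $CL^{j+2}$ of the prescribed contribution of the punctures for each selected tie at level $j$, and within $CmL^s$ of it for every tie at level $s+1$.

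With probability at least $2^{-s-1}$, the discussion above provides a message whose list contains $y$ and for which all the rank estimates hold. Choose a rational basis among the cycles $\widehat\kappa$ greedily, starting with the selected ties of the lowest level. By Lemma \ref{lem:inj}, this list has at most
$$N(x,y)=(CL^2)^{h_Z}\,m^{Cm/L}\prod_{j=0}^sL^{h_Z-|I_j|/2+q+Cm/L}$$
elements.

Now exchange $x$ and $y$, keeping their relative position. The set of prongs used at level $s-j$ is the complement of $I_j$. Since there are $2h_Z$ prongs,
\begin{equation}\label{eq:product}
N(x,y)N(y,x)\leq L^{Cm}(mL^s)^{C(q+m/L)}L^{sh_Z}.
\end{equation}

For each $x$, make the random choices in advance for every level and every set of prongs. Let $K_1(x,y)$ be the expectation of $\sum1/\sharp(\text{list})$, summed over the messages whose list contains $y$, and let $K_2(x,y)=K_1(y,x)$. The rows of $K_1$ and the columns of $K_2$ have sums at most $C^{sm}$. For our pairs, $K_1(x,y)\geq2^{-s-1}/N(x,y)$ and $K_2(x,y)\geq2^{-s-1}/N(y,x)$. The proposition follows from (\ref{eq:product}).\qed

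\section{Models and separating multicurves}
\subsection{Models}
A \emph{model} is a point $X\in\T(S)$ glued edge to edge from at most $Cn$ unit squares and from flat cylinders of circumference four, with the following properties.
\begin{itemize}
\item There is one half-infinite cylinder at each puncture. Every boundary circle of a cylinder is bordered by a ring of four squares.
\item The cores of the finite cylinders form a multicurve containing every curve with $M_c(X)>C$.
\item The height of the cylinder with core $c$ is a power of two within a factor $C$ of $M_c(X)$.
\end{itemize}
With a suitable fixed choice of these constants, every point of $\T(S)$ is within distance $C$ of a model. Indeed, the thick part has bounded geometry and area at most $Cn$. So it can be cut into at most $Cn$ triangles uniformly bi-Lipschitz to equilateral ones (cf.\ \cite[Section 4.5]{Buser}), and each triangle can be cut into three squares. The thin parts are conformally flat cylinders. We use a bounded portion at each end to pass to circumference four, and distort the rest by a bounded amount.

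For $u\in(\frac14,\frac13)$, draw in each square the four segments parallel to the sides at distance $u$, and delete the loose ends which stop at cylinders. The complementary regions are discs, together with one annulus or punctured disc for each cylinder. In each cylinder, restore one loose end and continue it straight across, or to the puncture. We call this edge the \emph{transversal} of the cylinder. The result is a graph $\mathcal G_u(X)$ with at most $Cn$ edges. Its complementary regions are discs, the punctures are vertices of valence one, and its isotopy class does not depend on $u$.

Choose a spanning tree of this graph and $2g$ further edges, so that the complement of their union is a disc. Walking around that disc gives $n$ disjoint arcs joining the punctures cyclically. Join the $2g$ edges through the tree to one puncture, to obtain $2g$ disjoint loops. Together these form a system $\alpha_X\in\mathcal A(S)$ which runs along each edge at most $C$ times. In particular it has at most $C$ ends at each puncture, and meets the core of each cylinder at most $C$ times.

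Let $\Omega$ be the countable set of models equipped with these choices. The group $\M(S)$ acts on $\Omega$, and torsion-free subgroups act freely. We refer to all the data of an element of $\Omega$ except the heights as its \emph{cell structure}. There are at most $C^n$ maps of genus $g$ with at most $Cn$ edges \cite{BC}, and the stabilizer of $\alpha_X$ has order at most $Cn$. Hence:
\begin{enumerate}
\item[(B)] At most $C^n$ cell structures have a given arc system $\alpha_X$.
\end{enumerate}

Fix $\Lambda\geq C$, and call a curve \emph{long} for $X$ if $M_c(X)>\Lambda$. The word refers to the cylinder around the curve.

\begin{lemma}\label{lem:L1}
Let $X,Y\in\Omega$ and $\Lambda'\geq\Lambda$. Let $\Pi$ be a set of curves which are long for both $X$ and $Y$, and suppose that $M_c(X),M_c(Y)\leq\Lambda'$ for $c\notin\Pi$. Then there are multitwists $\sigma,\sigma'$ about the long curves of $X$ and of $Y$, respectively, such that
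$$i(\sigma\alpha_X,\sigma'\alpha_Y)\leq Cn\Lambda e^{d(X,Y)}.$$
Moreover, the absolute values of their exponents outside $\Pi$ add up to at most $Cn\Lambda'e^{d(X,Y)}$.
\end{lemma}
\begin{proof}
Identify $X$ and $Y$ by the Teichm\"uller map. Obtain $Q$ from $\mathcal G_u(X)$ by deleting the transversals of the punctures and of $\Pi$. Obtain $P\subset Q$ by also deleting those of the other long curves. Define $P'\subset Q'\subset\mathcal G_{u'}(Y)$ in the same way.

As $u$ varies, $P$ sweeps out strips of total area at most $Cn\Lambda$, with bounded overlap, on which $|du|=1$. By the coarea formula, the average of $|P\cap P'|$ is at most $C$ times the sum of $\int|du\wedge du'|$ over pairs of strips. The same holds for $Q$ and $Q'$, with $\Lambda'$ in place of $\Lambda$. Using Cauchy--Schwarz as in (A.5), we find $u,u'$ for which the graphs are transverse and
$$|P\cap P'|\leq Cn\Lambda e^{d(X,Y)},\qquad|Q\cap Q'|\leq Cn\Lambda'e^{d(X,Y)}.$$

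Each transversal missing from $P$ lies in its own complementary annulus or punctured disc. The graph $P$ cuts the edges of $Q'$ into pieces. Using a simple path in the dual graph, replace each missing transversal by an arc in the same region, with the same endpoints, which meets each piece at most once. The new graph $\mathcal G^+$ is isotopic to $\sigma\mathcal G_u(X)$ for a multitwist $\sigma$ about long curves. In total the new arcs meet $P'$ at most $|P\cap P'|+Cn$ times, and $Q'$ at most $|Q\cap Q'|+Cn$ times. Next replace the transversals missing from $P'$ in the same way, with $\mathcal G^+$ in the role of $Q'$. This defines $\sigma'$. The two new graphs cross at most $Cn\Lambda e^{d(X,Y)}$ times, which proves the first assertion.

Let $c\notin\Pi$ be long for $X$. It cannot be isotoped off $Q'$, so $Q'$ contains a path across its annulus. The exponent of $D_c$ in $\sigma$ is the difference of the algebraic intersection numbers of this path with the old and the new transversal. Summing over $c$ bounds the exponents of $\sigma$. For $\sigma'$, use paths in the graph obtained from $\mathcal G^+$ by deleting the transversals of the punctures and of $\Pi$. That graph meets $Q'$ at most $Cn\Lambda'e^{d(X,Y)}$ times, so the same argument applies.
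\end{proof}

\subsection{Separating multicurves}
We use the separator theorem in the following form \cite{LT,GHT}. Given $k'\geq1$ and a graph of genus at most $g$ with $N$ vertices of bounded valence, one can delete at most $CN/\sqrt{k'}$ edges so that every component has at most $k'$ vertices.

\begin{lemma}\label{lem:cut}
Let $A\geq2$, and let $\alpha,\beta\in\mathcal A(S)$ satisfy $i(\alpha,\beta)\leq nA^2$. Suppose that they have at most $C$ ends at each puncture, and meet each component of a multicurve $\Pi$ at most $C$ times. Then there is a multicurve $\gamma\supset\Pi$ with $i(\gamma,\alpha),i(\gamma,\beta)\leq Cn$ such that the components $Z$ of $S\setminus\gamma$ satisfy
\begin{equation}\label{eq:small}
\sum_{|\chi(Z)|>CA^6}|\chi(Z)|\leq n/A.
\end{equation}
\end{lemma}
\begin{proof}
Put $\alpha,\beta,\Pi$ in minimal position, cut along $\Pi$, and collapse each new boundary circle to a puncture. Then $\alpha\cup\beta$ becomes a graph of bounded valence with at most $CnA^2$ vertices, whose faces are discs. Delete at most $n/A$ edges so that every component has at most $CA^6$ vertices.

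Let $U$ be a regular neighborhood of what remains, together with the faces none of whose edges was deleted. Each component of $U$ has $|\chi|\leq CA^6$. The complement of $U$ has no punctures, and is made of discs and of one band for each deleted edge. So its components of negative Euler characteristic have total $|\chi|$ at most $n/A$. The boundary $\partial U$ meets the graph at most $2n/A$ times.

Let $\gamma$ consist of $\Pi$ and of $\partial U$, with inessential, peripheral and repeated curves discarded. Each component of $S\setminus\gamma$ is obtained from one component of $U$ or of its complement by attaching discs, punctured discs and annuli. This does not increase $|\chi|$.
\end{proof}

\section{Upper bounds for orbit growth}
\noindent{\bf Standing Assumption:} $G$ acts trivially on $H_1(S;\mathbb Z/3)$.

\medskip
By \cite{Ivanov}, $G$ is then torsion free, and an element of $G$ which preserves a multicurve preserves each of its components and each complementary region. We also use the Tits alternative from \cite{Ivanov}: a subgroup of $\M(S)$ without non-abelian free subgroups is virtually abelian.

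\subsection{The estimate for one step}
Given integers $p\geq2$ and $\tau\geq1$, put
$$T=p\tau,\qquad A=e^T,\qquad\Lambda=e^\tau,\qquad L=\lceil\Lambda^3\rceil,\qquad k=\lceil A^7\rceil.$$
Call a curve \emph{intermediate} for $X$ if $\Lambda<M_c(X)\leq A^6$. Let $C_0$ be a sufficiently large constant depending only on $g$. For an integer $q\geq0$, define a kernel on $\Omega$ by
$$K_q(X,Y)=w(X)^{-1/2}w(Y)^{-1/2}$$
if there are models $X=X_0,X_1,\dots,X_p=Y$ with $d(X_i,X_j)\leq|i-j|\tau+C_0$ and with at most $q$ intermediate curves in total. Otherwise put $K_q(X,Y)=0$.

\begin{proposition}\label{prop:step}
If $\tau$ is large in terms of $p$ and $g$, and $n$ is large in terms of $\tau$, $p$ and $g$, then
$$\log\|K_q\|_G\leq T\Big(\frac h2+Cq+Ck\,r_k(G)\Big)+C\tau n.$$
\end{proposition}
\begin{proof}
A \emph{cut model} is a triple $(X,\sigma,\gamma)$ with $X\in\Omega$ such that
\begin{itemize}
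\item $\sigma$ is a multitwist about at most $q$ cylinder cores of $X$, whose exponents have total absolute value at most $CnA^7$;
\item $\gamma$ is a multicurve satisfying (\ref{eq:small}) and $i(\gamma,\sigma\alpha_X)\leq Cn$;
\item every curve crossing $\gamma$ has $M_c(X)\leq A^6$.
\end{itemize}
For a given $X$ there are at most $C^nA^{Cq}$ choices of $\sigma$, since $(n/q)^q\leq e^n$. There are then at most $C^n$ choices of $\gamma$, by Lemma \ref{lem:count}(1).

Consider cut models $(X,\sigma,\gamma)$ and $(Y,\sigma',\gamma)$ with the same multicurve. Let $Z_j$ be the components of $S\setminus\gamma$, and put
$$m_j=|\chi(Z_j)|+2,\qquad\alpha_j=\sigma\alpha_X|_{Z_j},\qquad\beta_j=\sigma'\alpha_Y|_{Z_j}.$$
Let $s_j$ be the least positive integer with $i(\alpha_j,\beta_j)\leq m_jL^{s_j}$. Let $q_j\leq Cm_j$ be the largest size of a multicurve in $Z_j$ all of whose components have $d_c(\alpha_j,\beta_j)>L$.

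\medskip
\noindent\underline{Claim 1:} If $K_q(X,Y)>0$, then $X$ and $Y$ extend to such cut models with
\begin{equation}\label{eq:profile}
\sum_jm_jL^{s_j}\leq CnL^2A,\qquad\sum_jq_j\leq q+Cpn/\Lambda.
\end{equation}

\begin{proof}[Proof of Claim 1]
Let $\Pi$ be the set of curves with $M_c(X)>A^3$. By (A.1), these curves are long for every $X_i$, and all other curves have $M_c(X_i)\leq A^6$. Thus at most $q$ curves outside $\Pi$ are long for some $X_i$. Lemma \ref{lem:L1} with $\Lambda'=A^6$ gives $\sigma,\sigma'$ with
$$i(\sigma\alpha_X,\sigma'\alpha_Y)\leq Cn\Lambda A\leq nA^2,$$
and Lemma \ref{lem:cut} gives $\gamma\supset\Pi$. Now delete from $\sigma$ and $\sigma'$ the twists about $\Pi$. This changes neither the restrictions to the $Z_j$ nor the intersection numbers with $\gamma$. We obtain two cut models which satisfy the first inequality.

For the second, take multicurves realizing the numbers $q_j$, and discard the at most $q$ components which are long for some $X_i$. Let $c$ be a remaining component. A multitwist about long curves of $X_i$ moves $\alpha_{X_i}$ by at most $C$ for $d_c$. Indeed, if $c$ crosses none of these curves, this is (A.3). If it crosses one of them, that curve meets both arc systems at most $C$ times, and (A.4) applies. Now apply Lemma \ref{lem:L1} and (A.4) to each of the $p$ pairs $X_i,X_{i+1}$. By the triangle inequality and (A.3), the sum of $d_c(\alpha_j,\beta_j)$ over the remaining components is at most $Cpn\Lambda^2$. Each term exceeds $L\geq\Lambda^3$, which proves the claim.
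\end{proof}

Define a kernel $\widetilde K$ on cut models to be $K_q(X,Y)$ when the multicurves agree and (\ref{eq:profile}) holds, and zero otherwise. Let $\widetilde K_\gamma$ be its restriction to the cut models with multicurve $\gamma$, and let $G_\gamma$ be the stabilizer of $\gamma$. By Claim 1 and Lemma \ref{lem:kernel}(3),(5),
\begin{equation}\label{eq:lift}
\|K_q\|_G\leq C^nA^{Cq}\sup_\gamma\|\widetilde K_\gamma\|_{G_\gamma}.
\end{equation}
Fix $\gamma$, and let $K'$ be the indicator function of (\ref{eq:profile}), viewed as a kernel on $\prod_j\mathcal A(Z_j)$.

\medskip
\noindent\underline{Claim 2:} $\|\widetilde K_\gamma\|_{G_\gamma}\leq(CT)^{Cn}A^{|\gamma|+Cq}\,\|K'\|_{G_\gamma}$.

\begin{proof}[Proof of Claim 2]
We use Lemma \ref{lem:kernel}(4). By symmetry, it is enough to fix $X$ and all the $\beta_j$, and to sum $K_q(X,Y)$ over the possible pairs $(Y,\sigma')$.

By Lemma \ref{lem:count}(2) and (B), the cell structure of $\sigma'Y$ has at most $C^n$ possibilities modulo $\Tw(\gamma)$. The cylinders of $\sigma'Y$ have the same cores as those of $Y$, so there are then at most $C^nA^{Cq}$ possibilities for $\sigma'$. Each height has at most $CT$ possible values. For a core crossing $\gamma$ this follows from $M_c(Y)\leq A^6$. Any other core is fixed by $\Tw(\gamma)$, and (A.1) compares $M_c(Y)$ with $M_c(X)$. Thus $(Y,\sigma')$ lies in one of at most $(CT)^{Cn}A^{Cq}$ orbits of $\Tw(\gamma)$.

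By (A.3) and (A.5), the number of points in one orbit with $d(X,Y)\leq T+C_0$ is at most
$$\prod_{c\in\gamma}CA\sqrt{M_c(X)M_c(Y)}\leq C^nA^{|\gamma|}\sqrt{w(X)w(Y)}.$$
The last factor cancels the weight in $K_q$.
\end{proof}

\noindent\underline{Claim 3:} $\log\|K'\|_{G_\gamma}\leq T\big(\frac h2-|\gamma|+Cq+Ck\,r_k(G)\big)+C\tau n$.

\begin{proof}[Proof of Claim 3]
We have $s_j\log L\leq\log(L^2A)+L^{s_j}/(L^2A)$. So (\ref{eq:profile}) implies that
\begin{equation}\label{eq:concave}
\prod_jL^{s_j\epsilon_j}\leq L^{Cn}A^{\sum_j\epsilon_j}\qquad\text{whenever }0\leq\epsilon_j\leq Cm_j.
\end{equation}
In particular $\sum_js_jm_j\leq Cpn$, and there are at most $C^{pn}$ possible families $(s_j,q_j)$. Fix one. Let $K^{(j)}$ be the indicator function of the pairs in $\mathcal A(Z_j)$ with these values $s_j,q_j$. The product of the $K^{(j)}$ is the composition of the kernels which apply $K^{(j)}$ in coordinate $j$ and leave the other coordinates unchanged. By Lemma \ref{lem:kernel}(3), its norm is at most
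$$\prod_j\sup_H\|K^{(j)}\|_H,$$
where $H$ runs over the stabilizers in $G_\gamma$ of points of $\prod_{i\neq j}\mathcal A(Z_i)$.

Suppose that $Z_j$ is a sphere with $4\leq m_j\leq k$ punctures, and supports no non-abelian free subgroup of $G$. A subgroup $H_0$ of finite index in $H$ acts trivially on each punctured surface $Z_i$ with $i\neq j$. Its elements are products of mapping classes supported in $Z_j$ with elements of $\Tw(\gamma)$, and the latter commute with both kinds of factor. So $[H_0,H_0]$ is supported in $Z_j$, and is virtually abelian by the Tits alternative. Hence $H$ is amenable. Since $L\geq C\log^2k$ for large $\tau$, Lemma \ref{lem:kernel}(2) and Proposition \ref{prop:half} give
$$\|K^{(j)}\|_H\leq C^{s_jm_j}L^{Cm_j}(kL^{s_j})^{C(q_j+m_j/L)}L^{s_jh_{Z_j}/2}.$$

A pair of pants has a bounded number of arc systems, and contributes a factor $C$. For every other $Z_j$ we use the bound $\|K^{(j)}\|_H\leq L^{Cs_jm_j}$, which follows from Lemma \ref{lem:count}(1). Such a piece has $m_j>k$, or has positive genus, or is a sphere with $m_j\leq k$ supporting a non-abelian free subgroup of $G$. By (\ref{eq:small}), the sum of $m_j$ over these pieces is at most $3n/A+kg+k\,r_k(G)$.

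The dimensions of the spaces $\T(Z_j)$ add up to $h-2|\gamma|$. Multiplying our estimates and using (\ref{eq:profile}) and (\ref{eq:concave}), we get
$$\log\|K'\|_{G_\gamma}\leq T\Big(\frac h2-|\gamma|\Big)+CT\Big(q+k\,r_k(G)+kg+\frac{pn}{\Lambda}\Big)+C(\tau+p)n.$$
For large $\tau$ we have $p\leq\tau$ and $Tp\leq\Lambda$. For large $n$ we have $Tkg\leq n$. The claim follows.
\end{proof}

For large $\tau$ we also have $\log(CT)\leq\tau$. The proposition now follows from (\ref{eq:lift}), Claim 2 and Claim 3.
\end{proof}

\subsection{The critical exponent}
We now drop the standing assumption.

\begin{theorem}\label{thm:main}
For every $g\geq0$ and $\epsilon>0$ there are $k$ and $n_0$ such that $\delta_G\leq(\frac12+\epsilon)h+k\,r_k(G)$ for all $n\geq n_0$ and all subgroups $G$ of $\M(S_{g,n})$.
\end{theorem}
\begin{proof}
Passing to a subgroup of finite index does not change $\delta_G$ and does not increase $r_k(G)$. So we may assume that $G$ acts trivially on $H_1(S;\mathbb Z/3)$.

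Fix $p\geq2$. Choose integers $\tau_1<\dots<\tau_{p^2}$, large enough for Proposition \ref{prop:step}, with $\tau_{l+1}\geq6p\tau_l$. On a given model, a curve is then intermediate for at most one of these scales. Let $T_*$ and $k_*$ be the largest of the corresponding values of $T$ and $k$, and take $n$ large enough for all the scales. Fix $o\in\Omega$ and a large $R$.

Let $\phi\in G$ satisfy $d(o,\phi o)\leq R$. Parametrize the geodesic from $o$ to $\phi o$ by arclength, and extend it as a constant path in both directions. At each integer time choose a model within distance $C$ of the path, equal to $o$ at times $\leq0$ and to $\phi o$ at times $\geq R$. The models at times in $[-2T_*,R+2T_*]$ have at most $CnR$ curves with $M_c>1$ in total. So there are a scale $\tau=\tau_l$ and a residue class modulo $\tau$ such that the models at times in this class have at most $CnR/(p^2\tau)$ intermediate curves in total.

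Starting from the time in $(-\tau,0]$ which belongs to this class, group these models into $N=\lceil R/T\rceil+1$ consecutive blocks of duration $T=p\tau$. Let $q_b\leq Cpn$ be the number of intermediate curves in block $b$. Then
\begin{equation}\label{eq:few}
T\sum_{b=1}^Nq_b\leq CnR/p.
\end{equation}
Let $X$ be the model shared by two consecutive blocks. By (A.2), twisting produces at least $w(X)$ distinct models within distance $C$ of $X$. They all have the same weight $w$ and the same number of intermediate curves. If $C_0$ was chosen large enough, any of them can replace $X$, independently at each junction. Therefore
$$(K_{q_1}K_{q_2}\cdots K_{q_N})(o,\phi o)\geq1/w(o).$$

For each scale there are at most $(Cpn)^N$ sequences $(q_b)$. Sum the last inequality over $\phi$, and use Lemma \ref{lem:kernel}(1), Proposition \ref{prop:step} and (\ref{eq:few}). Letting $R\to\infty$, we obtain
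$$\delta_G\leq\frac h2+Ck_*r_{k_*}(G)+\frac{Cn}p.$$
Here $C$ depends only on $g$. Choose $p$ so that $Cn/p\leq\epsilon h$ for all $n\geq5$, and take $k\geq Ck_*$.
\end{proof}

\section{Applications}
In the first three paragraphs $g$ is fixed and $n\to\infty$.

\medskip
\noindent\textbf{Groups without large products.}~~If $G$ does not contain $F_2\times F_2$, then $r_k(G)\leq1$ for every $k$. Theorem \ref{thm:main} gives $\delta_G\leq(\frac12+o(1))h$, uniformly in $G$. This is the upper bound in Corollary \ref{cor:intro}. It applies to free groups, hyperbolic groups, Veech groups, and purely pseudo-Anosov groups, and in particular to convex cocompact groups. More generally, $G$ contains a free abelian group of rank $r_k(G)$. So a subgroup with $\delta_G\geq(\frac12+\epsilon)h$ has virtual cohomological dimension at least $cn$ for large $n$, where $c>0$ depends only on $g$ and $\epsilon$.

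\medskip
\noindent\textbf{Point-pushing and Brunnian subgroups.}~~The point-pushing subgroup $\pi_1(S_{g,n-1})$ is free, and it is normal in the pure mapping class group. The latter has purely exponential growth and a strongly contracting element. Under these hypotheses, every infinite normal subgroup has more than half of the ambient exponent \cite[Theorem 1.1]{AC}. Hence the point-pushing subgroup has exponent $n+o(n)$, which completes the proof of Corollary \ref{cor:intro}. The same argument applies to the Brunnian subgroup of $\M(S_{0,n})$. That group is purely pseudo-Anosov \cite{Whittlesey}, so in genus zero the bound is also sharp for this class.

\medskip
\noindent\textbf{Statistically convex cocompact examples.}~~Let $H$ be the twist group of a pants decomposition. It has rank $h/2$, and its elements with exponents at most $e^R$ move a base point by at most $R+O(1)$. So $\delta_H\geq h/2$. Free products of a twist group with a cyclic pseudo-Anosov group are among the examples of Yang \cite{Yang} to which the counting formula of \cite{GM} is applied. They do not contain $F_2\times F_2$. When the twist group is $H$, the exponent in that formula is therefore $(\frac12+o(1))h$, whatever the pseudo-Anosov generator.

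\medskip
\noindent\textbf{Closed surfaces.}~~The fixed set of a hyperelliptic involution in $\T(S_{g,0})$ is an isometric copy of $\T(S_{0,2g+2})$. Its centralizer acts there as $\M(S_{0,2g+2})$, with kernel of order two \cite{FM}. Apply Theorem \ref{thm:main} in genus zero to torsion-free subgroups of finite index. For every $\epsilon>0$ we obtain $c>0$ such that, for large $g$, every subgroup of the hyperelliptic mapping class group with exponent at least $(2+\epsilon)g$ contains a direct product of $cg$ non-abelian free groups.

\end{document}
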